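\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SA}{\mathrm{SA}}

\begin{document}

\title[Growth of the von Neumann Constant]{Growth of the Constant in von Neumann's Inequality through Conservative Systems}
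\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_d(n)$ be the best constant in von Neumann's inequality for $d$ commuting contractions and scalar polynomials of total degree at most $n$. Hartz proved that $K_d(n)=O((\log n)^{d-2})$. By following the flow of energy in conservative multidimensional systems, we prove that $K_d(n)\geq(\log n)^{d-3-o(1)}$. The same two bounds hold for the cost of dilating a $d$-parameter semigroup of contractions up to time $n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In 1951 J. von Neumann \cite{vN} proved that $\|p(T)\|\leq\|p\|_\infty$ for every contraction $T$ on a Hilbert space and every polynomial $p$. B. Sz.-Nagy \cite{SN} explained this by a unitary dilation, and T. And\^o \cite{An} extended both results to commuting pairs. For triples, S. Parrott \cite{Par} showed that the dilation may fail to exist, and the inequality was disproved in \cite{Var} and \cite{CD}. Positive results therefore need extra hypotheses. For instance, E. Shamovich and V. Vinnikov \cite{SV} dilate the semigroup generated by commuting dissipative operators that embed into a suitable Livsic vessel.

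How far from a dilation can a general tuple be? For $p\in\C[z_1,\ldots,z_d]$ let $\|p\|_\infty$ be its maximum modulus on $\T^d$, and let $\|p\|_{\SA}$ be the supremum of $\|p(T)\|$ over all $d$-tuples of commuting contractions. Put
\[
K_d(n)=\sup\{\|p\|_{\SA}:\ \deg p\leq n,\ \|p\|_\infty\leq1\},
\]
where $\deg$ is the total degree. The problem of its growth for fixed $d$ goes back to the 1970s, see \cite{Dix}, \cite[Ch.~5]{Pau} and \cite[Ch.~1]{Pis}. M. Hartz \cite{Har} proved that $K_d(n)=O((\log n)^{d-2})$. Very recently S. K. Ray \cite{Ray} announced that $K_3(n)$ is unbounded. We do not use his result.

The purpose of this paper is to show that the bound of Hartz is, in every dimension, essentially within one logarithm of the truth:
\begin{equation}\label{eq:intro}
\frac{(\log n)^{d-3}}{(\log\log n)^{C}}\leq K_d(n)\leq C(\log n)^{d-2}.
\end{equation}
The lower bound is attained with scalar polynomials and with matrices of size polynomial in $n$. The same estimates govern the semigroups studied in \cite{SV}, once the embedding hypothesis is dropped. We do not close the remaining gap, and for $d=3$ the lower bound in \eqref{eq:intro} is empty.

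As in \cite{SV}, the tool is a conservative multidimensional system, but here it serves to obstruct a dilation. By a theorem of J. Agler \cite{Ag}, $p/\|p\|_{\SA}$ is the transfer function of such a system. Its energy balance says that the energy of an impulse travels along a random increasing path in $\N^d$. We build a bounded polynomial with about $L^{d-1}$ pieces at pairwise incomparable scales, where $L$ is roughly $\log n$. To reproduce a piece, a path has to match its scale in $d-2$ coordinates, and one path can do so for only $O(L^2)$ pieces. The quotient is $L^{d-3}$. The use of incomparable scales is borrowed from discrepancy theory and range searching \cite{Roth,Cha}.

In Section \ref{sec:systems} we attach random paths to a system and show how to pass to a coarser lattice. In Section \ref{sec:scale} we estimate a transfer function at one scale. The estimate requires a density against which the Herglotz--Agler functions of any three of the variables are uniformly integrable in the sense of Definition \ref{dfn:tame}. We call such densities tame.

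In Section \ref{sec:seed} we construct a bounded polynomial that correlates poorly with Herglotz--Agler functions of three variables. In Section \ref{sec:tame} we form a Riesz product from it, and obtain a tame density that lives where a positive pluriharmonic function of mean one is very large.

In Section \ref{sec:main} we state the main theorem and deduce its consequences for matrices and semigroups. The theorem is proved in Section \ref{sec:proof}.

Throughout, $d\geq3$, $\N=\{0,1,\ldots\}$, $\one=(1,\ldots,1)$ and $|a|=\sum a_j$. The letters $C,c$ denote positive constants that depend only on $d$ and may change from line to line. Tori carry normalized Haar measure. For a power series $G$ and a trigonometric polynomial $\phi$ we write $\langle G,\phi\rangle=\sum\widehat G(a)\overline{\widehat\phi(a)}$.

\section{Conservative Systems and Random Paths}\label{sec:systems}

We use a variant of the standard conservative systems on $\N^d$, for which see \cite{BSV}.

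\begin{dfn}
A \emph{system} in $d$ variables consists of a Hilbert space $\cH=\cH_1\oplus\cdots\oplus\cH_d$, a unitary $V$ on $\cH$ and unit vectors $x_0,y_0\in\cH$. Let $P_j$ be the projection onto $\cH_j$ and $Z=\sum z_jP_j$. The \emph{transfer function} is
\[
G(z)=\langle Z(I-VZ)^{-1}x_0,y_0\rangle,\qquad z\in\D^d.
\]
The \emph{adjoint system} is obtained by replacing $(V,x_0,y_0)$ with $(V^*,y_0,x_0)$.
\end{dfn}

Agler's theorem \cite{Ag} states the following. If $F$ is holomorphic on $\D^d$ and $\|F(T)\|\leq1$ for all commuting tuples of strict contractions, then $F=\mathsf D+\mathsf CZ(I-\mathsf AZ)^{-1}\mathsf B$ for some decomposed space $\cH$ and some unitary $\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)$ on $\cH\oplus\C$.

\begin{lem}\label{lem:real}
If $F$ is as above and $F(0)=0$, then $F$ is the transfer function of a system. If $g$ is holomorphic on $\D^d$, $g(0)=1$ and $\re g(T)\geq0$ for all commuting tuples of strict contractions, then $(g-1)/2$ is the transfer function of a system.
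\end{lem}
\begin{proof}
Since $\mathsf D=0$, both $x_0=\mathsf B1$ and $y_0=\mathsf C^*1$ are unit vectors. Let $V$ be the Sz.-Nagy dilation of $\mathsf A$, which is block triangular on $\cK_+\oplus\cH\oplus\cK_-$, and adjoin $\cK_\pm$ to $\cH_1$. As $Z$ is block diagonal, $Z(VZ)^r$ compresses to $Z(\mathsf AZ)^r$. This proves the first claim.

For the second, apply Agler's theorem to $F=(g-1)/(g+1)$. Then $V=\mathsf A+\mathsf B\mathsf C$ is unitary and $\mathsf CZ(I-VZ)^{-1}\mathsf B=F/(1-F)=(g-1)/2$.
\end{proof}

The \emph{state} of a system is defined by
\[
x(0)=x_0,\qquad x(a)=V\sum_jP_jx(a-e_j)\quad(a\in\N^d\setminus\{0\}),
\]
with $x=0$ off $\N^d$. Write $(a,j)$ for the edge from $a$ to $a+e_j$. For $a\neq0$ we have the energy balance
\[
\sum_j\|P_jx(a)\|^2=\sum_j\|P_jx(a-e_j)\|^2.
\]
Let $\gamma$ be the random path that starts at $0$ and moves from $a$ to $a+e_j$ with probability $\|P_jx(a)\|^2/\|x(a)\|^2$. By induction, it visits $a$ with probability $\|x(a)\|^2$ and uses the edge $(a,j)$ with probability $\|P_jx(a)\|^2$. We denote the state and the path of the adjoint system by $y$ and $\gamma_*$.

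Let $\Sigma\ni0$ be a lower set for the coordinatewise order on $\N^d$, and let $\partial\Sigma$ be the set of edges leaving it. A path uses at most one edge of $\partial\Sigma$.

\begin{lem}\label{lem:cut}
For $n\in\N^d\setminus\Sigma$ we have
\begin{equation}\label{eq:cut}
\widehat G(n)=\sum_{(a,j)\in\partial\Sigma}\langle P_jx(a),y(n-a-e_j)\rangle.
\end{equation}
Moreover, $y(n)$ is the coefficient of $z^n$ in
\begin{equation}\label{eq:cuty}
(I-V^*Z)^{-1}V^*\sum_{(a,j)\in\partial\Sigma}z^{a+e_j}P_jy(a).
\end{equation}
\end{lem}
\begin{proof}
Summing over the increasing paths from $0$ to $n$, with steps $j_1,\ldots,j_r$, we have
\[
\widehat G(n)=\sum\langle P_{j_r}V\cdots VP_{j_1}x_0,y_0\rangle,\qquad
y(n)=\sum V^*P_{j_r}\cdots V^*P_{j_1}y_0,
\]
and similarly for $x$. Group the paths by the edge through which they leave $\Sigma$.
\end{proof}

Let $M$ be a $d$-tuple of positive integers, and let $Mu$ denote the coordinatewise product. The \emph{cell} $u\in\N^d$ is the set of $a$ with $Mu\leq a\leq Mu+M-\one$.

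\begin{lem}\label{lem:coarse}
Given a system and $M$, there is a system whose transfer function $G_M$ satisfies
\[
\widehat{G_M}(u)=\widehat G(Mu+M-\one),\qquad u\neq0,
\]
and whose path uses $(u,j)$ with the probability that $\gamma$ passes from cell $u$ to cell $u+e_j$. The same relation holds between its adjoint path and $\gamma_*$.
\end{lem}
\begin{proof}
Let $\widetilde\cH_j$ be a direct sum of copies of $\cH_j$, one for each lattice line in direction $j$ that meets cell $0$. Run through the points $a$ of this cell in order of increasing $|a|$, and apply $V$ to the $d$ summands that belong to the lines through $a$. The product is a unitary $\widetilde V$. It maps the vectors on the edges entering a cell to those on the edges leaving it.

Let $\widetilde x_0$ be the list of the vectors $P_jx(a)$ on the edges $(a,j)$ leaving cell $0$. It is a unit vector, because $\gamma$ leaves that cell exactly once. By induction, $\widetilde P_j\widetilde x(u)$ is the list of the vectors $P_jx(a)$ on the edges from cell $u$ to cell $u+e_j$. This is the claim about $\gamma$.

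After the reflection $a\mapsto M-\one-a$, the operator $\widetilde V^*$ is the result of the same construction for the adjoint system. Define $\widetilde y_0$ accordingly, so that its entry on the line of an edge $(a,j)$ entering cell $0$ is $P_jy(M-\one-a-e_j)$. The claim about $\gamma_*$ follows. Finally, $\widehat{G_M}(u)=\sum_j\langle\widetilde P_j\widetilde x(u-e_j),\widetilde y_0\rangle$ is the right side of \eqref{eq:cut} for $n=Mu+M-\one$ and $\Sigma=\{a:a\not\geq Mu\}$.
\end{proof}

\section{Estimate at a Single Scale}\label{sec:scale}

From now on $U$ denotes a three-element subset of $\{1,\ldots,d\}$. A \emph{$U$-slice} of a function on $\T^d$ is the function on $\T^3$ obtained by fixing the variables outside $U$.

\begin{dfn}\label{dfn:tame}
Let $\cP$ be the set of functions $\re g$ on $\T^3$, where $g$ is holomorphic near $\overline\D^3$ and $\re g(T)\geq0$ for every commuting triple of contractions. Let $\cP_U$ be the set of continuous functions on $\T^d$ all of whose $U$-slices lie in $\cP$. An integrable function $\mu\geq0$ on $\T^d$ is \emph{$\lambda$-tame} if
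\[
\int W\mu\leq\lambda\int W\qquad\text{for all }U\text{ and all }W\in\cP_U.
\]
\end{dfn}

The sets $\cP$ and $\cP_U$ are rotation invariant convex cones of nonnegative functions, and they contain $1$.

Let $J\leq Q$ be positive integers, with $Q$ a power of two, and put $B=(d+3)Q$. The normalized Rudin--Shapiro polynomial $\rho$ of degree $Q-1$ has coefficients $\pm Q^{-1/2}$ and satisfies $\|\rho\|_\infty\leq\sqrt2$, see \cite{Rud}. For $\zeta_1,\zeta_2\in\T$ let
\begin{equation}\label{eq:Psi}
\Psi(z)=(z_1\cdots z_d)^J\rho(\zeta_1z_1z_2\cdots z_d)\,\rho(\zeta_2z_1z_2^2\cdots z_d^d).
\end{equation}
Then $|\Psi|\leq2$. Its exponents are the vectors $(J+r+jr')_{j=1}^d$ with $0\leq r,r'<Q$, and its coefficients have modulus $1/Q$. An exponent is determined by any two of its coordinates.

Let $\Sigma$ be the set of points of $\N^d$ with at least three zero coordinates, and let $\cX$ be the set of edges of $\partial\Sigma$ that end in $[0,B)^d$. If $(a,j)\in\cX$, then the zero coordinates of $a$ form a three-element set $U$, and $j\in U$.

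\begin{prop}\label{prop:scale}
Let $\mu$ be a $\lambda$-tame trigonometric polynomial of degree less than $J$ in each variable. Let $G$ be the transfer function of a system, and let $\epsilon,\epsilon_*$ be the probabilities that $\gamma,\gamma_*$ use an edge of $\cX$. Then
\[
|\langle G,\Psi\mu\rangle|\leq C\lambda\big((\epsilon+\epsilon_*)\log B+J^dQ^{-1/2}\big).
\]
\end{prop}
\begin{proof}
For $j\in U$ define on $\T^d$
\[
\xi_{U,j}=\sum_az^aP_jx(a),\qquad\eta_{U,j}=\sum_a\bar z^aP_jy(a),
\]
summing over those $a$ with zero set $U$ for which $(a,j)\in\cX$. These functions take values in $\cH_j$ and do not depend on the variables in $U$. Also $\sum\|\xi_{U,j}\|_2^2=\epsilon$ and $\sum\|\eta_{U,j}\|_2^2=\epsilon_*$. Put
\[
\xi=\sum z_j\xi_{U,j},\qquad\eta=\sum\bar z_j\eta_{U,j},\qquad\eta_0=\sum_{a\in\Sigma\cap[0,B)^d}\bar z^ay(a).
\]
A path has at most $dB$ points in $[0,B)^d$, so $\|\eta_0\|_2^2\leq dB$.

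The spectrum of $\Psi\mu$ lies in $[1,B)^d$. For $n$ in this box apply \eqref{eq:cut}, and expand $y(n-a-e_j)$ by \eqref{eq:cuty} whenever $n-a-e_j\in\N^d\setminus\Sigma$. The coefficients of $(I-V^*Z)^{-1}$ are the adjoints of those of $(I-ZV)^{-1}$. Hence $\widehat G(n)$ is the $n$-th Fourier coefficient of
\begin{equation}\label{eq:split}
\langle\xi,\eta_0+V^*\eta\rangle+\langle\mathcal R\xi,V^*\eta\rangle,\qquad\mathcal R=\sum_{r=1}^{dB}(ZV)^r.
\end{equation}

The first term of \eqref{eq:split} is a sum of at most $C$ monomial multiples of functions $\langle\alpha,\beta\rangle$. Here $\|\alpha\|_2\leq1$, $\|\beta\|_2\leq\sqrt{dB}$, and each of $\alpha,\beta$ is independent of some three variables. Fix $v\in\Z^d$, and consider the pairs $(a,a')$ of frequencies of $\alpha$ and $\beta$ for which $a-a'-v$ is an exponent of $\Psi$. Either member of a pair determines three coordinates of that exponent, hence the exponent, hence the other member. By the Cauchy--Schwarz inequality,
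\[
\Big|\int\langle\alpha,\beta\rangle\,\overline{z^v\Psi}\Big|\leq Q^{-1}\|\alpha\|_2\|\beta\|_2\leq CQ^{-1/2}.
\]
Since $\mu$ has at most $(2J)^d$ coefficients, each of modulus at most $\lambda$, the first term contributes at most $C\lambda J^dQ^{-1/2}$.

For the second term take $0<t<1$. On $\T^d$ the operator $ZV$ is unitary, and
\[
H(z)=\re\,(I+tZV)(I-tZV)^{-1}=\sum_{r\in\Z}t^{|r|}(ZV)^r\geq0.
\]
We have $\mathcal R(z)=\int_\T H(\omega z)\mathcal D_t(\omega)\,d\omega$ with $\mathcal D_t(\omega)=\sum_{r=1}^{dB}t^{-r}\bar\omega^r$. By the usual estimate for the Dirichlet kernel, $\|\mathcal D_t\|_1\leq C\log B$ when $t$ is close to $1$. Fix such a $t$, fix $\omega$, and write $H=H(\omega z)$. Positivity gives
\[
|\langle H\xi,V^*\eta\rangle|\leq C\sum_{U,j}\big(\langle H\xi_{U,j},\xi_{U,j}\rangle+\langle VHV^*\eta_{U,j},\eta_{U,j}\rangle\big).
\]

A $U$-slice of $W=\langle H\xi_{U,j},\xi_{U,j}\rangle$ is the real part of
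\[
g(z_U)=\langle(I+t\omega ZV)(I-t\omega ZV)^{-1}\xi_{U,j},\xi_{U,j}\rangle.
\]
If commuting contractions are substituted for $z_U$, then $t\omega ZV$ becomes a strict contraction. Thus $W\in\cP_U$. At $z_U=0$ we have $Z^*\xi_{U,j}=0$, since $j\in U$. Therefore $g(0)=\|\xi_{U,j}\|^2$ and $\int W=\|\xi_{U,j}\|_2^2$. The same argument applies to $\eta_{U,j}$, with $VZ$ in place of $ZV$, because $Z\eta_{U,j}=0$ at $z_U=0$. Tameness now yields
\[
\int|\langle H\xi,V^*\eta\rangle|\,\mu\leq C\lambda(\epsilon+\epsilon_*).
\]
Integrate against $|\mathcal D_t(\omega)|$ and use $|\Psi|\leq2$.
\end{proof}

\section{A Lacunary Polynomial}\label{sec:seed}

We start with a lexicographic product, as in the extremal examples for the Erd\H os--Szekeres theorem \cite{ES}. Let $\varepsilon^1,\ldots,\varepsilon^E$ be the $E=2^d-2$ nonconstant vectors in $\{\pm1\}^d$. For an integer $q\geq2$ put $\Lambda=\{1,\ldots,q\}^E$ and $D=q^E$. Define linear orders $<_1,\ldots,<_d$ on $\Lambda$ by
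\[
\sigma<_i\sigma'\iff\varepsilon^t_i(\sigma'_t-\sigma_t)>0\ \text{ at the first }t\text{ with }\sigma_t\neq\sigma'_t.
\]
Let $r_i(\sigma)\in\{1,\ldots,D\}$ be the rank of $\sigma$ in $<_i$, and put $n_\sigma=(4^{r_i(\sigma)})_{i=1}^d$.

Let $i\neq j$. On a set where $<_i$ and $<_j$ agree, any two elements first differ at an index $t$ with $\varepsilon^t_i=\varepsilon^t_j$. There are $E/2-1$ such indices, so the set has at most $\sqrt D/q$ elements.

\begin{lem}\label{lem:majority}
If $G$ is the transfer function of a system in the three variables $z_U$, then $\sum_{\sigma\in\Lambda}|\widehat G(n_\sigma|_U)|\leq3\sqrt D/q$.
\end{lem}
\begin{proof}
Write $n=n_\sigma|_U$. Say that a path \emph{meets} $\sigma$ if it contains a point $a$ with $n_i/2\leq a_i\leq n_i$ for two indices $i\in U$.

Apply \eqref{eq:cut} to the lower set of those $a$ for which $a_i\geq n_i/2$ holds for at most one $i$. Only edges $(a,j)$ with $a+e_j\leq n$ contribute, and a path that uses one of them meets $\sigma$. Since there are three variables, the reflected edges $(n-a-e_j,j)$ leave the lower set of points with at most one coordinate greater than $n_i/2$. So a path uses at most one reflected edge, and if it does, it meets $\sigma$. The Cauchy--Schwarz inequality gives
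\[
|\widehat G(n)|\leq\tfrac12\big(\Pr(\gamma\text{ meets }\sigma)+\Pr(\gamma_*\text{ meets }\sigma)\big).
\]
The intervals $[4^r/2,4^r]$ are disjoint. Hence $<_i$ and $<_j$ agree on the set of $\sigma$ that a given increasing path meets through the indices $i,j$. Each path therefore meets at most $3\sqrt D/q$ elements of $\Lambda$.
\end{proof}

The next lemma iterates the $SU(2)$ nonlinear Fourier transform, see \cite{AMT}. The use of such recursions to prescribe lacunary coefficients of bounded analytic functions goes back to Fournier \cite{Fou}.

\begin{lem}\label{lem:nlft}
There is a trigonometric polynomial $p$ in the variables $w_\sigma$, $\sigma\in\Lambda$, with $|p|\leq1$ and the following properties. Every monomial of $p$ involves an odd number of variables, with exponents $\pm1$, and for each $i$ its $<_i$-largest variable has exponent $+1$. The monomials in one variable add up to $2^{-E}D^{-1/2}\sum w_\sigma$.
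\end{lem}
\begin{proof}
For each word $\tau$ of length at most $E$ we define $p_\tau$, depending on those $w_\sigma$ for which $\sigma$ extends $\tau$. Put $p_\sigma=w_\sigma$ for $\sigma\in\Lambda$. For shorter $\tau$ let $p_\tau$ be half of the upper right entry of
\[
\prod_{r=1}^q\begin{pmatrix}1&q^{-1/2}p_{\tau r}\\-q^{-1/2}\overline{p_{\tau r}}&1\end{pmatrix}.
\]
The $r$-th factor is $(1+|p_{\tau r}|^2/q)^{1/2}$ times a unitary. By induction $|p_\tau|\leq\frac12e^{1/2}\leq1$. Explicitly,
\[
p_\tau=\frac12\sum_{l\text{ odd}}\ \sum_{r_1<\cdots<r_l}(-1)^{(l-1)/2}q^{-l/2}\,p_{\tau r_1}\overline{p_{\tau r_2}}\,p_{\tau r_3}\cdots p_{\tau r_l}.
\]
Each order $<_i$ arranges the blocks $\tau1,\ldots,\tau q$ either increasingly or decreasingly. The $<_i$-largest variable of a monomial thus comes from the first or the last factor, and neither is conjugated. By induction $p=p_\emptyset$ has the required properties.
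\end{proof}

For a continuous function $\nu\geq0$ on $\T^3$, let $\cN(\nu)$ be the least constant such that
\[
\int W^{1/3}\nu\leq\cN(\nu)\Big(\int W\Big)^{1/3},\qquad W\in\cP.
\]
The point of the next proposition is that the excess $R^{-3}$ is much smaller than $\|f\|_2^2$.

\begin{prop}\label{prop:seed}
For every integer $R\geq2$ there is a polynomial $f$, divisible by $z_1\cdots z_d$ and of degree at most $\exp(R^C)$, such that $\|f\|_\infty\leq1/2$, $\|f\|_2\geq c/R$, and every slice of $1+\re f$ satisfies $\cN\leq1+2R^{-3}$.
\end{prop}
\begin{proof}
Take $q=R^2$ and $\delta=1/R$. Convolve the polynomial $p$ of Lemma \ref{lem:nlft} with the probability density $\prod(1+2\delta\re w_\sigma)$. This multiplies a monomial in $l$ variables by $\delta^l$. Divide by $2$, substitute $w_\sigma=z^{n_\sigma}$, and call the result $f$.

The exponent of $z_i$ in a monomial of $f$ is a signed sum of distinct powers of $4$ whose largest term is positive. It lies in $[1,2\cdot4^D]$ and determines the original monomial. Therefore
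\[
f=2^{-E-1}\delta D^{-1/2}\sum_\sigma z^{n_\sigma}+f_1,
\]
where the two summands are orthogonal and every slice of $f_1$ has $L^2$ norm at most $\delta^3/2$. Only the bound on $\cN$ remains to be proved.

Fix a $U$-slice and let $W=\re g\in\cP$. Adding a small positive constant and normalizing, we may assume that $g(0)=1$ and that $\re g(T)$ is bounded away from zero. We use Kolmogorov's device of taking a root. Let $h=g^{1/3}$. By von Neumann's inequality for a half-plane, $\re h(T)\geq0$ for all commuting triples of contractions. Lemmas \ref{lem:real} and \ref{lem:majority} give $\sum|\widehat h(n_\sigma|_U)|\leq6\sqrt D/q$.

Since $|\arg h^2|\leq\pi/3$, we have $\int|h|^2\leq2\int\re h^2=2$. Since $\cos3\vartheta\leq\cos^3\vartheta$ for $|\vartheta|\leq\pi/6$, we have $W^{1/3}\leq\re h$. As $\int hf=0$ on the slice,
\[
\int W^{1/3}(1+\re f)\leq1+\frac12\Big|\int h\bar f\Big|\leq1+\frac12\Big(\frac{3\delta}q+\delta^3\Big)=1+2R^{-3}.\qedhere
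\]
\end{proof}

\section{Concentrated Tame Densities}\label{sec:tame}

For a positive integer $M$ write $z^{[M]}=(z_j^M)_j$, and for a tuple $M$ write $z^{[M]}=(z_j^{M_j})_j$. Let $\Phi_M$ be the product of the Fej\'er kernels of degree $M-1$ in the variables at hand. On $\T^3$ we have $\Phi_M=|\ell|^2$, where $\ell(z)=M^{-3/2}\sum_{a\in[0,M)^3}z^a$.

\begin{lem}\label{lem:product}
For continuous $\nu,\nu'\geq0$ on $\T^3$,
\[
\cN\big((\Phi_M*\nu)(z)\,\nu'(z^{[M]})\big)\leq\cN(\nu)\,\cN(\nu').
\]
\end{lem}
\begin{proof}
Let $W=\re g\in\cP$ and $\zeta\in\T^3$. Put
\[
W_\zeta(w)=M^{-3}\sum_{z^{[M]}=w}W(z)\Phi_M(z\bar\zeta).
\]
The weights in this sum add up to $1$, and $\int W_\zeta=(\Phi_M*W)(\zeta)$.

We claim that $W_\zeta\in\cP$. Let $S_j(w_j)$ act on the $j$-th factor of $(\C^M)^{\otimes3}$ by $e_r\mapsto e_{r+1}$ for $0\leq r<M-1$ and $e_{M-1}\mapsto w_je_0$. For $w\in\T^3$ this is multiplication by $z_j$ on the $L^2$ space of the uniform measure on $\{z:z^{[M]}=w\}$, written in the orthonormal basis of monomials. Hence $W_\zeta(w)=\re\langle g(S(w))v,v\rangle$, where $v$ is the coefficient vector of $\ell(z\bar\zeta)$. If $T_1,T_2,T_3$ are commuting contractions, then so are the operators $S_j(T_j)$. This proves the claim.

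By concavity,
\[
\int W(z)^{1/3}\Phi_M(z\bar\zeta)\nu'(z^{[M]})\,dz\leq\int W_\zeta^{1/3}\nu'\leq\cN(\nu')\,(\Phi_M*W)(\zeta)^{1/3}.
\]
Integrate against $\nu(\zeta)$, and note that $\Phi_M*W$ lies in $\cP$ and has the same mean as $W$.
\end{proof}

\begin{prop}\label{prop:tame}
For every integer $R\geq2$ there is a polynomial $g$ such that $\nu=\re g$ is positive on $\T^d$ and:
\begin{enumerate}
\item $g-1$ is divisible by $z_1\cdots z_d$, and $\deg g,\ \|g\|_\infty\leq\exp(R^C)$;
\item $\int|g|\leq R^3$ and $\int\nu^{1/2}\leq e^{-cR}$;
\item there is a $C$-tame function $\mu_0\leq\nu$ with $\int\mu_0\geq1/2$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $f$ from Proposition \ref{prop:seed}. Put $n_0=\deg f$, $u=\re f$, $M=6R^3n_0^{d+1}$ and $s=R^3$. Define
\[
\nu_t(z)=\prod_{r=0}^{t-1}\big(1+u(z^{[M^r]})\big),\qquad g(z)=1+\sum_{t=0}^{s-1}f(z^{[M^t]})\,\nu_t(z).
\]
Then $\re g=\nu_s>0$. Each exponent of each variable in the $t$-th summand is at least $M^t-n_0(M^t-1)/(M-1)\geq1$. This gives (1). Each $\nu_t$ has mean $1$, so $\int|g|\leq1+s/2\leq s$.

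Since $|u|\leq1/2$, we have $\sqrt{1+u}\leq\psi:=1+u/2-u^2/16$. The trigonometric polynomial $\psi$ has degree less than $M$ in each variable, so the mean of $\prod_r\psi(z^{[M^r]})$ is the product of the means. Thus
\[
\int\nu^{1/2}\leq\big(1-\|f\|_2^2/32\big)^s\leq e^{-cR},
\]
which completes (2).

The polynomial $f$ has at most $n_0^d$ coefficients, each of modulus at most $1/2$. On every slice, therefore, $|\Phi_M*u-u|\leq\frac32n_0^{d+1}/M=R^{-3}/4$, and so $\nu_1\leq(1+R^{-3})\Phi_M*\nu_1$. Apply Lemma \ref{lem:product} repeatedly to $\nu_{t+1}(z)=\nu_1(z)\nu_t(z^{[M]})$. It shows that every slice of $\nu$ satisfies
\[
\cN\leq\big((1+R^{-3})(1+2R^{-3})\big)^s\leq e^3.
\]

We finish with the minimax argument behind the Nikishin--Maurey factorization theorems \cite{Mau}. Let $\mathcal W$ be the convex set of sums $W=\sum_UW_U$ with $W_U\in\cP_U$ and $\int W\leq1$. Integrating over slices and using Jensen's inequality, we get $\int W^{1/3}\nu\leq\binom d3e^3$. With $\lambda=\big(2\binom d3e^3\big)^3$ it follows that
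\[
\max_{0\leq\chi\leq1}\int\chi\,(1-W/\lambda)\,\nu\geq\int\big(1-(W/\lambda)^{1/3}\big)\nu\geq\tfrac12,\qquad W\in\mathcal W.
\]
The functions $\chi$ form a weak-$*$ compact convex subset of $L^\infty$. The first integral is affine in $W$, and affine and weak-$*$ continuous in $\chi$. By the minimax theorem \cite{Fan}, a single $\chi$ makes it at least $1/2$ for all $W\in\mathcal W$. Then $\mu_0=\chi\nu$ has mass between $1/2$ and $1$ and is $\lambda$-tame.
\end{proof}

\section{Von Neumann's Inequality and Dilation of Semigroups}\label{sec:main}

\begin{thm}\label{thm:main}
For every $d\geq3$ there is a constant $C$ such that, for all sufficiently large $n$,
\[
K_d(n)\geq\frac{(\log n)^{d-3}}{(\log\log n)^C}.
\]
\end{thm}

The proof occupies the next section. Before drawing consequences we recall the proof of the upper bound from \cite{Har}, since we need it for matrix coefficients. Let $h$ be the Taylor polynomial of degree $n\geq2$ of $(1-z)^{-1/2}$, so that $\|h\|_2^2\leq C\log n$. If $\deg p\leq n$, then
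\[
p(T)=\int_\T h(\bar zT_d)\,p(T_1,\ldots,T_{d-1},z)\,h(\bar zT_d)\,dz.
\]
By the Cauchy--Schwarz inequality and Parseval's identity, removing a variable costs at most the factor $\|h\|_2^2$. And\^o's theorem handles the last two variables. Hence, also for matrix polynomials,
\begin{equation}\label{eq:hartz}
\|p(T)\|\leq C(\log n)^{d-2}\|p\|_\infty.
\end{equation}

For $N\times N$ matrices, Daher's upper bound for the constant is of order $(\log N)^d$, see \cite[Cor.~4.21]{Pis}. We obtain the following lower bound.

\begin{cor}\label{cor:matrices}
For large $N$ there are $d$ commuting contractive $N\times N$ matrices and a polynomial $p$ with $\|p\|_\infty=1$ and $\|p(T)\|\geq(\log N)^{d-3}(\log\log N)^{-C}$.
\end{cor}
\begin{proof}
Choose $p$ of degree at most $n$ with $\|p\|_\infty=1$, commuting contractions $T$, and unit vectors $x,y$ with $|\langle p(T)x,y\rangle|\geq K_d(n)/2$. Note that $\sum|\widehat p(a)|\leq(n+1)^d$. Let $S$ be the nilpotent Jordan block of size $r=(n+1)^{d+1}$, and let $v=r^{-1/2}(1,\ldots,1)$. Then $\langle S^kv,v\rangle=1-k/r$ for $k\leq n$. Passing to $T_j\otimes S$, $x\otimes v$ and $y\otimes v$ thus changes $\langle p(T)x,y\rangle$ by at most $1$. Restrict to the invariant subspace generated by $x\otimes v$, whose dimension is at most $r^d$. Take the largest $n$ with $r^d\leq N$, and pad with zeros.
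\end{proof}

Let $A=(A_1,\ldots,A_d)$ be commuting bounded dissipative operators on $\cH$, and write $tA=\sum t_jA_j$. Define $\Delta(A,\tau)$ as the infimum of $\|X\|\|Y\|$ over all strongly continuous unitary representations $\pi$ of $\R^d$ on a space $\cK$ and all $X,Y\colon\cH\to\cK$ such that
\[
e^{itA}=Y^*\pi(t)X,\qquad t\in[0,\tau]^d.
\]
If $A$ has the dissipative embedding property of \cite{SV}, then $\Delta(A,\tau)=1$ by the main theorem of that paper. So $\Delta(A,\tau)$ is a lower bound for the condition number of any similarity that takes $A$ to a tuple with this property.

\begin{cor}\label{cor:semigroup}
For all sufficiently large $\tau$,
\[
\frac{(\log\tau)^{d-3}}{(\log\log\tau)^C}\leq\sup_A\Delta(A,\tau)\leq C(\log\tau)^{d-2},
\]
where $A$ runs over the commuting dissipative $d$-tuples with $\|A_j\|\leq1$. Matrices suffice for the lower bound.
\end{cor}
\begin{proof}
For the upper bound put $T_j=e^{iA_j}$. By \eqref{eq:hartz} and the extension and representation theorems for completely bounded maps \cite[Ch.~8]{Pau}, there are a unitary representation $\pi_0$ of $\Z^d$ and operators with $\|X_0\|\|Y_0\|\leq C(\log\tau)^{d-2}$ such that $T^a=Y_0^*\pi_0(a)X_0$ for $a\in\N^d$, $|a|\leq d(\tau+1)$. Let $\cK$ consist of the functions on $\R^d$ with $f(s+a)=\pi_0(a)f(s)$, with the $L^2$ norm over $[0,1)^d$. Put $(\pi(t)f)(s)=f(s+t)$ and
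\[
(Xh)(s)=X_0e^{isA}h\quad(s\in[0,1)^d),\qquad Y^*f=\int_{[0,1)^d}e^{-isA}Y_0^*f(s)\,ds.
\]
Then $Y^*\pi(t)X=e^{itA}$ on $[0,\tau]^d$, and $\|X\|\|Y\|\leq e^d\|X_0\|\|Y_0\|$.

For the lower bound take $p$, $r$ and the matrices $T$ from the preceding proof. Replace $T$ by $(1-1/r)T$, which changes $p(T)$ by at most $1$. The matrices $A_j=i(I+T_j)(I-T_j)^{-1}$ commute, are dissipative, and have norm at most $2r$. Moreover $T_j=\int e^{itA_j}d\beta(t)$, where $\beta=\delta_0-2e^{-t}dt$ on $[0,\infty)$. Hence $p(T)=\int e^{itA}d\beta_p(t)$ with
\[
\beta_p=\sum_a\widehat p(a)\,\beta^{*a_1}\otimes\cdots\otimes\beta^{*a_d}.
\]
The Fourier transform of $\beta$ is unimodular, so $\|\int\pi\,d\beta_p\|\leq1$ for every $\pi$. Since $\int e^{t/2}d|\beta|=5$, the variation of $\beta_p$ outside $[0,Cn]^d$ is at most $(n+1)^d5^ne^{-Cn/2}\leq1$. Therefore
\[
K_d(n)/2-2\leq\|p(T)\|\leq2\Delta(A,Cn)+1.
\]
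Finally, $\Delta(A,Cn)=\Delta(A/2r,2Crn)$, and $2Crn$ is polynomial in $n$.
\end{proof}

\begin{rem}
Homogenizing a polynomial in $d-1$ variables and taking $T_d=I$ shows that the constant for homogeneous polynomials in $d\geq4$ variables is at least $(\log n)^{d-4-o(1)}$. The upper bound in \cite{Har} is $C(\log n)^{d-3}$.
\end{rem}

\begin{rem}
Let $\alpha_d=\limsup_n\log K_d(n)/\log\log n$. The proof of \eqref{eq:hartz} gives $\alpha_{d+1}\leq\alpha_d+1$. By Theorem \ref{thm:main}, the nondecreasing sequence $d-\alpha_d$ converges to a number in $[2,3]$. We have not determined this number.
\end{rem}

\section{Construction of the Polynomial (Proof of Theorem \ref{thm:main})}\label{sec:proof}

Let $L$ be a large integer, and put
\[
\cI=\{k\in\N^d:|k|=L\},\qquad m=|\cI|,
\]
so that $cL^{d-1}\leq m\leq CL^{d-1}$. Take $g$, $\nu$ and $\mu_0$ from Proposition \ref{prop:tame}, with $R\leq C\log L$ so large that $\sqrt m\int\nu^{1/2}\leq1/8$. We first prepare the piece that will be placed at each scale.

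\begin{lem}\label{lem:piece}
There are $J>\deg g$, a power of two $Q\geq m^2J^{2d}$ with $\log Q\leq R^C$, a polynomial $\Psi$ of the form \eqref{eq:Psi}, and a $C$-tame trigonometric polynomial $\mu$ of degree less than $J$ in each variable, such that
\[
\re\Big\langle\frac{\Psi\nu}{m-1+g},\Psi\mu\Big\rangle\geq cR^{-6}.
\]
\end{lem}
\begin{proof}
On $\T^d$ put
\[
\theta=\re\frac\nu{m-1+g}=\frac{\nu(m-1+\nu)}{|m-1+g|^2}\geq0.
\]
By the choice of $R$ and the bound $\int|g|\leq R^3$, the integral of $\nu$ over each of the sets $\{\nu<m\}$ and $\{|g|>8R^3\nu\}$ is at most $1/8$. Outside these sets $\theta\geq(9R^3)^{-2}$. As $\mu_0\leq\nu$ has mass at least $1/2$, we get $\int\theta\mu_0\geq cR^{-6}$.

We have $|m-1+g|\geq1$. By Bernstein's inequality, $\theta$ has Lipschitz constant at most $\exp(R^C)$, so $\|\Phi_J*\theta-\theta\|_\infty\leq\exp(R^C)J^{-1/2}$. We can therefore choose $J$ with $\deg g<J\leq\exp(R^C)$ such that $\mu=\Phi_J*\mu_0$ satisfies $\int\theta\mu\geq cR^{-6}$. The function $\mu$ is $C$-tame, being an average of rotations of $\mu_0$.

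Let $Q$ be the least power of two with $Q\geq m^2J^{2d}$. For each $z$, the mean of $|\Psi(z)|^2$ over $(\zeta_1,\zeta_2)\in\T^2$ is $1$. For some $\zeta_1,\zeta_2$ we thus have $\int|\Psi|^2\theta\mu\geq cR^{-6}$, which is the assertion.
\end{proof}

Since $J>\deg g$, the function $\Psi\nu$ is the restriction to $\T^d$ of a polynomial $\Theta$ divisible by $z_1\cdots z_d$. Put $F_0=\Theta/(m-1+g)$. Let $B=(d+3)Q$ as in Section \ref{sec:scale}, and let $M_k=(B^{k_1},\ldots,B^{k_d})$.

\begin{lem}\label{lem:glue}
There is a polynomial $p$ with $p(0)=0$, $\|p\|_\infty\leq6$ and $\deg p\leq2dB^{L+1}$, such that
\[
\widehat p(M_ku+M_k-\one)=\widehat{F_0}(u),\qquad k\in\cI,\quad u\in[0,B)^d.
\]
\end{lem}
\begin{proof}
Define
\[
F(z)=\frac{\sum_{k\in\cI}z^{M_k-\one}\,\Theta(z^{[M_k]})}{\sum_{k\in\cI}g(z^{[M_k]})}.
\]
The denominator has positive real part on $\T^d$, hence on $\overline\D^d$. So $F$ is holomorphic near $\overline\D^d$, and $F(0)=0$. Since $|\Theta|\leq2\re g$ on $\T^d$, we have $\|F\|_\infty\leq2$.

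Fix $k\in\cI$, and compute with power series modulo the ideal generated by the monomials $z_j^{B^{k_j+1}}$. Every other $k'\in\cI$ has $k'_j>k_j$ for some $j$. As $\Theta$ and $g-1$ are divisible by $z_j$, we get $\Theta(z^{[M_{k'}]})\equiv0$ and $g(z^{[M_{k'}]})\equiv1$. Consequently
\[
F(z)\equiv z^{M_k-\one}F_0(z^{[M_k]}),
\]
and $F$ has the required coefficients. They all have degree at most $n_1=dB^{L+1}$.

Let $\mathcal V$ be the de la Vall\'ee Poussin kernel, with $\|\mathcal V\|_1\leq3$, whose coefficients equal $1$ on $[-n_1,n_1]$ and vanish outside $[-2n_1,2n_1]$. Then $p(z)=\int_\T F(\bar\omega z)\mathcal V(\omega)\,d\omega$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:real}, $G=p/\|p\|_{\SA}$ is the transfer function of a system. For each $k\in\cI$ apply Lemma \ref{lem:coarse} with $M=M_k$. Let $\epsilon_k$ and $\epsilon_{*k}$ be the probabilities that the two paths of the resulting system use an edge of $\cX$. On $[1,B)^d$ its transfer function has the same coefficients as $F_0/\|p\|_{\SA}$. Lemma \ref{lem:piece} and Proposition \ref{prop:scale} give
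\begin{equation}\label{eq:each}
\frac{cR^{-6}}{\|p\|_{\SA}}\leq C\Big((\epsilon_k+\epsilon_{*k})\log B+\frac1m\Big).
\end{equation}

An edge of $\cX$ ends at a point with $d-2$ coordinates in $[1,B)$. By Lemma \ref{lem:coarse}, $\epsilon_k$ is therefore at most the probability that $\gamma$ contains a point $a$ with
\begin{equation}\label{eq:match}
B^{k_j}\leq a_j<B^{k_j+1}\qquad(j\in S)
\end{equation}
for some set $S$ of $d-2$ indices. Fix $S$ and an increasing path. The vectors $(k_j)_{j\in S}\in\{0,\ldots,L\}^S$ for which \eqref{eq:match} holds somewhere on the path form a chain, so there are at most $dL$ of them. Each is the restriction of at most $L+1$ elements of $\cI$. Taking expectations, we obtain $\sum_k\epsilon_k\leq CL^2$, and likewise $\sum_k\epsilon_{*k}\leq CL^2$.

Summing \eqref{eq:each} over $k\in\cI$ now yields
\[
\|p\|_{\SA}\geq\frac{c\,m}{R^6L^2\log B}\geq\frac{L^{d-3}}{(\log L)^C}.
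\]
We also have $\|p\|_\infty\leq6$ and $\log\deg p\leq L(\log L)^{C_1}$, where $C_1$ depends only on $d$. Given a large $n$, take $L=\lfloor\log n/(\log\log n)^{C_1}\rfloor$. Then $\deg p\leq n$, and the theorem follows.
\end{proof}

\end{document}
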